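\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Aff}{Aff^+}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
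\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Thin Kontsevich--Zorich monodromies]{Origamis with thin and Zariski dense Kontsevich--Zorich monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every sufficiently large genus $g$ there are infinitely many square-tiled surfaces whose Kontsevich--Zorich monodromy is Zariski dense in $\Sp(2g-2,\R)$ and thin. The same method gives pencils of hyperelliptic curves over $\PP^1\setminus\{0,1,\infty\}$ whose monodromy group is free and Zariski dense in $\Sp(2g,\R)$.
\end{abstract}

\maketitle

\section{Introduction}

Following Sarnak \cite{Sa}, a group of integer matrices is \textit{thin} if it has infinite index in the integer points of its Zariski closure, and \textit{arithmetic} otherwise. Monodromy groups of algebraic families can be of either kind, but thinness is hard to establish when the Zariski closure is a simple group of higher rank. Two known sources of thin groups are relevant here:
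\begin{itemize}
\item families of curves whose Jacobians have extra endomorphisms, such as some of the cyclic covers of Deligne and Mostow \cite{DM} and the non-arithmetic Teichm\"uller curves of genus two (see \cite[\S 3.2]{Sa}). The Zariski closure is then a proper subgroup of the symplectic group;
\item certain variations of Hodge structure of weight three, studied by Brav and Thomas \cite{BT}, Filip and Fougeron \cite{FF} and Filip \cite{Fi}. The Zariski closure is $\Sp(4)$, but these local systems are not the homology of families of curves.
\end{itemize}

Our subject is the Kontsevich--Zorich monodromy of an origami of genus $g$, that is, the image of its affine group in the symplectic group of the non-tautological homology, which has rank $2g-2$. Sarnak asked how often such groups are thin (see \cite{HM}). Hubert and Matheus \cite{HM} looked for a thin example with Zariski closure $\Sp(2g-2)$, and their candidate turned out to be arithmetic. Bonnafoux, Kany, Kattler, Matheus, Ni\~no, Sedano-Mendoza, Valdez and Weitze-Schmith\"usen \cite{BKK} point out that no such example is known. They prove arithmeticity for infinite families in genus three and for examples in genus four, and they present M\"oller's proof that arithmeticity always holds in genus two. Further arithmetic examples in genera four to six are given in \cite{KM,GS}. We show that thin examples exist, and that a single genus can contain infinitely many of them.

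\begin{theorem}\label{t.A}
For every sufficiently large $g$, there are infinitely many $\SL(2,\Z)$-orbits of reduced origamis of genus $g$ whose Kontsevich--Zorich monodromy is Zariski dense in $\Sp(2g-2,\R)$ and thin.
\end{theorem}

In fact we construct a three-dimensional affine invariant submanifold in which the affine group of \textit{every} origami acts faithfully on the non-tautological homology; see Theorem~\ref{t.precise}.

In a 2014 lecture, Katz \cite{Ka2} asked whether a one-parameter family of curves of genus $g\geq2$ can have thin monodromy with Zariski closure $\Sp(2g)$. A variant of our construction gives such families with only three singular parameters.

\begin{theorem}\label{t.B}
For every sufficiently large $g$, there are $P_0,P_1\in\overline{\Q}[z]$ such that $y^2=P_0(z)-tP_1(z)$ defines a smooth family of curves of genus $g$ over $t\in\C\setminus\{0,1\}$ whose monodromy representation $\pi_1(\C\setminus\{0,1\})\to\Sp(2g,\Z)$ is injective and has Zariski dense image. In particular, the image is thin.
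\end{theorem}

Our origamis are torus covers built from a planar graph shaped like a dumbbell. The Laplacian of this graph has one nonzero eigenvalue which is much smaller than the next. Multiplying the tautological plane by the corresponding eigenfunction gives an approximate second copy of it in the non-tautological cohomology. We show that the errors in this approximation are controlled along the whole Teichm\"uller geodesic, including its excursions into the cusps. As a result, no hyperbolic affine map acts trivially on the non-tautological homology.

The examples are hyperelliptic and have many conical points. We have not computed how large $g$ must be, and we say nothing about small genera or about the minimal strata.

\textbf{Structure of this article}. Section~\ref{s.prelim} contains criteria for thinness and for Zariski density, and the statement of our main estimate, Theorem~\ref{t.growth}. In Section~\ref{s.families} we construct the families and deduce Theorems~\ref{t.A} and~\ref{t.B} from this estimate. Section~\ref{s.growth} proves the estimate.

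\section{Preliminaries}\label{s.prelim}

\subsection{Kontsevich--Zorich monodromy of origamis}

We refer to \cite[\S2]{BKK} for background. Let $(X,\omega)$ be a reduced origami of genus $g$, with covering map $\pi\colon X\to\R^2/\Z^2$. The derivative $\Aff(X,\omega)\to\SL(2,\Z)$ has finite kernel, and its image has finite index. The kernel $H_1^{(0)}(X,\Z)$ of $\pi_*$ has rank $2g-2$ and is preserved by the affine group. The \textit{Kontsevich--Zorich monodromy} $\Gamma^{(0)}$ is the image of
\[
\rho\colon\Aff(X,\omega)\longrightarrow\Sp\big(H_1^{(0)}(X,\Z)\big).
\]
If $\varphi$ is a hyperbolic matrix, or an affine map with hyperbolic derivative, we write $\lambda(\varphi)>1$ for the spectral radius of that matrix. We prove thinness through faithfulness, as proposed in the final section of \cite{HM}.

\begin{lemma}\label{l.thin}
Suppose that $g\geq4$ and that $\ker\rho$ contains no hyperbolic element. Then $\rho$ is injective. If moreover $\Gamma^{(0)}$ is Zariski dense in $\Sp(2g-2,\R)$, then it is thin.
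\end{lemma}

\begin{proof}
A non-trivial normal subgroup of a lattice in $\PSL(2,\R)$ has full limit set, so it contains hyperbolic elements. Hence every element of $\ker\rho$ has derivative $\pm\Id$. It is then a conformal automorphism whose trace on $H_1(X,\Z)$ is $2g-2\pm2>2$, so it is the identity by the Lefschetz formula. Finally, $\Aff(X,\omega)$ contains no copy of $\Z^2$, while every finite index subgroup of $\Sp(H_1^{(0)}(X,\Z))$ contains one.
\end{proof}

\subsection{Zariski density in symplectic groups}

The end of the next proof is an argument of Kazhdan and Margulis (see \cite[\S5]{De}).

\begin{lemma}\label{l.density}
Let $W$ be a complex symplectic space and let $G\subset\Sp(W)$ be an algebraic subgroup whose identity component $G^\circ$ acts irreducibly. If $G$ contains a semisimple element $R$ with eigenvalues $i,-i,1,\dots,1$, then $G=\Sp(W)$.
\end{lemma}

\begin{proof}
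Identify $\mathfrak{sp}(W)$ with $\Sym^2W$. By Schur's lemma $R$ does not centralize the Lie algebra $\mathfrak g$ of $G$. So $\mathfrak g$ contains an eigenvector of $R$ with eigenvalue different from $1$. If $v_\pm\in W$ are the eigenvectors for $\pm i$, such an element lies in $v_+W$, in $v_-W$ or in $\C v_+^2+\C v_-^2$. It therefore has rank at most two.

By Borel's fixed point theorem, a Borel subgroup of $G^\circ$ fixes the line spanned by some element $vv'\in\mathfrak g$ of rank one or two. Being connected, it fixes both $\C v$ and $\C v'$, and these lines coincide because $W$ is irreducible. Thus $w^2\in\mathfrak g$ for all $w$ in the orbit $O=G^\circ v$, which is an irreducible variety spanning $W$. The bracket $[w^2,w'^2]$ equals $\langle w,w'\rangle ww'$ up to a nonzero constant. Hence $ww'\in\mathfrak g$ for $(w,w')$ in a non-empty Zariski open subset of $O\times O$, and so for all $w,w'\in O$. It follows that $\mathfrak g=\Sym^2W$.
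\end{proof}

To pass from a family of translation surfaces to the Teichm\"uller curves inside it, we use the following result.

\begin{theorem}[Eskin--Filip--Wright \cite{EFW}]\label{t.EFW}
Let $\cM$ be an affine invariant submanifold and let $V\subset H^1$ be a flat symplectic subbundle over $\cM$, orthogonal to the tautological plane, whose monodromy is Zariski dense in $\Sp(V)$. There is a finite union $\mathcal B$ of proper affine invariant submanifolds of $\cM$ such that the monodromy of $V$ over any affine invariant submanifold of $\cM$ not contained in $\mathcal B$ is Zariski dense in $\Sp(V)$.
\end{theorem}

Indeed, \cite[Theorem 1.1]{EFW} identifies these Zariski closures with algebraic hulls, \cite[Theorem 1.3]{EFW} says that the hulls agree up to finite index and compact factors, and $\Sp(V)$ is connected, simple and non-compact.

\subsection{Flat bundles on the pillowcase}\label{ss.pillow}

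Let $L=\Z^2$ and $\Lambda=\{(m,n)\in L: m+n\text{ even}\}$. Put $E=\R^2/\Lambda$ and $S=E/\{\pm1\}$. The pillowcase $S$ is a sphere of area one with four corners
\[
A=(0,0),\qquad C=(1,0),\qquad T_1=(\tfrac12,\tfrac12),\qquad T_2=(\tfrac12,-\tfrac12).
\]
Let $B$ be any point of $S\setminus\{A,C\}$. We call $A,B,C$ the \textit{marked points}. We identify $(S;A,B,C)$ with $(\PP^1;0,1,\infty)$ by an orientation-preserving homeomorphism, which is unique up to isotopy. Loops $a,b,c$ around the marked points, with $abc=1$, generate the fundamental group of their complement. For an integer $M\geq5$ consider the quotient
\[
\Delta=\langle a,b,c\mid a^M=b^2=c^M=abc=1\rangle .
\]

\begin{definition}\label{d.adm}
An orthogonal representation of $\Delta$ with finite image, on a Euclidean space $U$ of dimension at least two, is \textit{$M$-admissible} if for all $v\in U$
\begin{equation}\label{e.adm}
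|v|\leq M\big(|av+v|+|bv+v|\big)\quad\text{and}\quad|v|\leq M\big(|cv+v|+|bv+v|\big).
\end{equation}
We write $\mu_1\leq\mu_2\leq\dots\leq8$ for the eigenvalues of the quadratic form
\[
J(v)^2=|av-v|^2+|cv-v|^2 .
\]
\end{definition}

The representation $U$ defines a flat Euclidean bundle $\cU$ on $S\setminus\{A,B,C\}$. Let $\cU^-$ be its twist by the sign character of the double cover $E\to S$. We denote by
\[
V_B(U)\subset H^1\big(S\setminus\{A,B,C,T_1,T_2\},\cU^-\big)
\]
the space of classes which vanish near every puncture. If $\widehat S\to S$ is a finite Galois branched cover on which $\cU$ and $\cU^-$ become trivial, then $V_B(U)$ is the equivariant part of $H^1(\widehat S,\R)\otimes U$. So its elements have harmonic representatives. We write these as $u\,dx+v\,dy$, where $u$ and $v$ are sections of $\cU$.

Suppose that $\varphi\in\SL(2,\R)$ preserves $\Lambda$ and induces a map of $S$ fixing $B$ and $C$. A \textit{lift} of $\varphi$ is an isometric automorphism of the flat bundle $\cU$ covering this map. Every lift acts on $V_B(U)$. Our main estimate is the following.

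\begin{theorem}\label{t.growth}
For every $M$ there is a constant $C_0$ with the following property. Let $U$ be $M$-admissible with $C_0\mu_1<\mu_2$. Then for every $B\in S\setminus\{A,C\}$ and every hyperbolic $\varphi$ as above, each lift of $\varphi$ acts on $V_B(U)$ with spectral radius at least $\lambda(\varphi)^{1-C_0\sqrt{\mu_1}}$.
\end{theorem}

The constant depends neither on $\dim U$ nor on $B$. The independence of $B$ is what produces infinitely many origamis in one genus.

\section{Thinness of the monodromy of two families}\label{s.families}

In this section, the constants implied by $\lesssim$ and by the word ``bounded'' are absolute.

\subsection{The two families}\label{ss.families}

A \textit{dessin} is a connected graph embedded in the oriented sphere. Let $I$ be the set of sides of its edges and let $d=|I|$. The permutation $a$ moves a side one step along the boundary of its face, $b$ exchanges the two sides of each edge, and $c=(ab)^{-1}$. The cycles of $a$ and $c$ correspond to the faces and the vertices, and their lengths are the degrees. There is a Belyi map $\beta\in\overline\Q(z)$ of degree $d$ with monodromy $a,b,c$ around $0,1,\infty$. We call a face or a vertex \textit{odd} or \textit{even} according to its degree, and we let $o$ be the total number of odd faces and odd vertices.

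Fix once and for all a triangulation of the sphere, called the \textit{block}, which contains the following pairwise disjoint closed subcomplexes:
\begin{itemize}
\item three triangles with even vertices, called the \textit{ports};
\item an edge $e_{oo}$ with two odd ends, an edge $e_{oe}$ with one odd and one even end, and an edge $e_{ee}$ with two even ends;
\item a spare triangle, and a spare pair of adjacent triangles.
\end{itemize}
For instance, subdivide the icosahedron finely and insert a vertex of degree three in each of two distant triangles whose vertices have degree six.

Let $k\geq1$ and $\ell\geq k^2$. Take a path with $2k+\ell$ vertices. We call its first $k$ and last $k$ vertices \textit{hubs}, and the other $\ell$ vertices the \textit{neck}. Attach to every hub a \textit{leg}, which is a path with $\ell$ new vertices. The resulting tree has $n=2k+(2k+1)\ell$ vertices, all of degree at most three. Take one block for each vertex. For each edge, remove a port from each of the two blocks and glue the boundaries. This gives a triangulated sphere.

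In the first block, delete the common edge of the spare pair, and attach a pendant edge inside the spare triangle. This creates one face of degree four and one of degree five. Finally, choose $0\leq j\leq n$ and replace one edge by two parallel edges in each of $j$ blocks. The dessin has \textit{type I} if the doubled edges are copies of $e_{oo}$, and \textit{type II} if they are copies of $e_{oe}$. In both cases:
\begin{enumerate}
\item[(P1)] all degrees are bounded, and every block contains a triangle and an odd vertex (one of the ends of $e_{oe}$);
\item[(P2)] all faces have degree two or three, except for one of degree four and one of degree five, and the latter contains both sides of some edge.
\end{enumerate}

\textbf{Type I.} Let $B\in S$ be different from the corners. Let $X_B$ be the normalized fibre product of $E\to S$ and $\beta$, with the translation structure pulled back from $E$. (Origamis obtained from dessins by such fibre products appear in \cite{Mo}.) The images of the surfaces $X_B$ under $\GL^+(2,\R)$ are the surfaces
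\begin{equation}\label{e.X}
y^2=\beta(z)\big(\beta(z)-t_1\big)\big(\beta(z)-t_2\big),\qquad\omega\in\C^*\cdot\frac{d\beta}{y},
\end{equation}
with distinct $t_1,t_2\in\C\setminus\{0,1\}$. They form a locus $\cM$ of torus covers with one free pair of branch points $\pm B$. This is an affine invariant submanifold of complex dimension three: two periods of the torus and the position of $B$ are local coordinates.

The double cover \eqref{e.X} of the $z$-line has $2d+o$ branch points, so its genus is $d+o/2-1$. Let $U\subset\R^I$ be the subspace of vectors with coordinate sum zero. Since the $z$-line has genus zero,
\[
H^1(X_B,\R)=V_B(\R^I)=H^1(E,\R)\oplus V_B(U).
\]
If $B$ has rational coordinates, an element of $\GL^+(2,\Q)$ turns $X_B$ into a reduced origami $\mathcal O_B$, and $V_B(U)$ is dual to $H_1^{(0)}(\mathcal O_B,\R)$. Up to $\GL^+(2,\R)$ these are all the origamis in $\cM$, because $\omega$ has zeros over $A$ and over $B$.

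\textbf{Type II.} Let $z_1,z_2\in\beta^{-1}(\infty)$ be the ends of the edge $e_{ee}$ in the last block. Choose the coordinate $z$ so that $\beta(\infty)=1$, and consider
\begin{equation}\label{e.Y}
Y_t\colon\quad y^2=(z-z_1)(z-z_2)\,\beta(z)\big(\beta(z)-1\big)\big(\beta(z)-t\big),\qquad t\in\C\setminus\{0,1\}.
\end{equation}
Write $\beta=p/q$ in lowest terms. As $p-q$ is a square, \eqref{e.Y} is equivalent to $y^2=h(z)(p(z)-tq(z))$, where $h$ is the square-free part of $(z-z_1)(z-z_2)pq$. For $t\neq0,1$ the right hand side has degree $d+o+2$ and simple roots. So this is a smooth family of the form required in Theorem~\ref{t.B}, of genus $(d+o)/2$.

In this case let $U=\R^I$, where $a$ acts as before and $b$ exchanges the two sides of the edge $z_1z_2$ with an extra sign $-1$. Then $c=(ab)^{-1}$ is a signed permutation, and the product of its signs along a cycle is $-1$ exactly at $z_1$ and $z_2$. Thus $\cU$ is the direct image under $\beta$ of the quadratic character ramified at $z_1$ and $z_2$. Placing $T_2$ at $1$ and $T_1$ at $t$, we get
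\[
H^1(Y_t,\R)=V_B(U)\qquad\text{with }B=T_2.
\]

The next statement contains Theorems~\ref{t.A} and~\ref{t.B}.

\begin{theorem}\label{t.precise}
Let $0<\kappa<1$. The following holds for all sufficiently large $g$.
\begin{enumerate}
\item There is a dessin of type I for which the origamis $\mathcal O_B$ have genus $g$, and every hyperbolic affine map $\varphi$ of every $\mathcal O_B$ acts on $H_1^{(0)}$ with spectral radius at least $\lambda(\varphi)^{1-\kappa}$. The representation $\rho$ is injective for every $\mathcal O_B$. These origamis lie in infinitely many $\SL(2,\Z)$-orbits, and for all but finitely many of these orbits $\Gamma^{(0)}$ is Zariski dense in $\Sp(2g-2,\R)$ and thin.
\item There is a dessin of type II for which $Y_t$ has genus $g$ and the monodromy representation is injective with Zariski dense image in $\Sp(2g,\R)$.
\end{enumerate}
\end{theorem}

\subsection{Small eigenvalues}

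The following estimate is a discrete version of Cheeger's dumbbell example.

\begin{lemma}\label{l.gap}
For both types, $U$ is $M$-admissible with an absolute constant $M$, and
\[
\mu_1\lesssim\frac1{k\ell^2},\qquad\mu_2\gtrsim\frac1{\ell^2}.
\]
\end{lemma}

\begin{proof}
By (P1), $a$ and $c$ have bounded order. On the sides of a triangle we have $2v=(1-a+a^2)(av+v)$. If two sides $x,x'$ are related by $a$ or $b$, then $\big||v(x)|-|v(x')|\big|$ is at most the absolute value of a coordinate of $av+v$ or $bv+v$ at $x$ or $x'$. Every side is at bounded distance from a triangle. So $|v(x)|$ is controlled by boundedly many nearby coordinates of $av+v$ and $bv+v$, and summing squares gives the first inequality in \eqref{e.adm}. The second follows in the same way, with odd vertices in place of triangles.

Let $\phi\in\R^I$ be constant on each block, equal to $1$ on the first $k$ hubs and their legs, equal to $0$ on the last $k$ hubs and their legs, and linear along the neck. For both types $J(\phi)^2\lesssim1/\ell$, and the squared distance from $\phi$ to the constants is $\gtrsim k\ell$. This gives the bound on $\mu_1$.

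Now let $v\in\R^I$, and let $x_1,x_2$ be sides in the first and last block. Evaluating $|v|$ on one side in each block gives a function $\bar v$ on the tree. The sum of its squared increments is $\lesssim J(v)^2$, and $|v|^2\lesssim\sum\bar v^2+J(v)^2$. By the Cauchy--Schwarz inequality, at each hub
\[
\bar v^2\lesssim H:=v(x_1)^2+v(x_2)^2+kJ(v)^2 .
\]
Likewise, the sum of $\bar v^2$ over a leg or the neck is $\lesssim\ell H$ plus $\ell^2$ times the sum of the squared increments along it, starting from a hub. Adding these $2k+1$ estimates and using $k^2\leq\ell$, we get
\[
|v|^2\lesssim k\ell\big(v(x_1)^2+v(x_2)^2\big)+\ell^2J(v)^2 .
\]
For type I, the min-max principle shows that the third eigenvalue on $\R^I$, which is $\mu_2$, is $\gtrsim\ell^{-2}$. For type II, take $x_2$ in the cycle of $c$ at $z_1$. A bounded power of $c$ acts by $-1$ on this cycle, so $|v(x_2)|\lesssim J(v)$. Hence $|v|^2\lesssim\ell^2J(v)^2$ on the hyperplane $v(x_1)=0$, and again $\mu_2\gtrsim\ell^{-2}$.
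\end{proof}

\subsection{Zariski density for the two families}

\begin{lemma}\label{l.irred}
The permutation group generated by $a$ and $b$ contains the alternating group $A_d$. For both types, $U$ is absolutely irreducible.
\end{lemma}

\begin{proof}
By (P2), $a^{12}$ is a $5$-cycle. Consider an invariant partition of $I$ into parts of size at least two. A $5$-cycle cannot move a part, so its support lies in a single part. That part is preserved by $a$, and by $b$ because of (P2), so it is all of $I$. The group is thus primitive, and it contains $A_d$ by Jordan's theorem. This settles type I.

For type II, suppose that a non-scalar Hermitian matrix $H$ commutes with $a$ and $b$. By $2$-transitivity its diagonal is constant and its other entries have the same nonzero modulus. By $3$-transitivity $H_{xy}H_{yz}H_{zx}$ is the same for all ordered triples of distinct sides, so it is real. After a real rescaling and the addition of a scalar matrix, the diagonal entries, the moduli and the triple products all equal $1$. Then $H$ has rank one, and its image is spanned by a common eigenvector of $a,b,c$ with no zero coordinate. The eigenvalue of $a$ is $1$, since there are faces of degrees three and four. So the eigenvalues of $b$ and $c$ are $\pm1$. This is impossible, because an even power of $c$ acts by $-1$ on the cycle at $z_1$.
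\end{proof}

\begin{proposition}\label{p.density}
The monodromy of $V=V_B(U)$ over each of the families \eqref{e.X} and \eqref{e.Y} is Zariski dense in $\Sp(V)$.
\end{proposition}

\begin{proof}
For type I, fix $t_2$ and let $t=t_1$ vary. For both types $V$ is then a middle convolution in the sense of Katz \cite{Ka1}. Formula \eqref{e.MC} and the irreducibility below are standard \cite{Ka1,DR}, and we recall their proofs. We complexify $U$ and $V$.

\textit{Generators.} Let $\tau,\gamma_1,\gamma_2$ be standard loops around $t,0,1$, and for type I let $\gamma_3$ be a loop around $t_2$. In $\cU^-$ the loop $\tau$ acts by $-1$ and $\gamma_i$ acts by $A_i$, where
\[
(A_1,A_2,A_3)=(-a,b,-1)\ \text{ for type I},\qquad(A_1,A_2)=(-a,-b)\ \text{ for type II}.
\]
Each class in $V$ contains a unique cocycle $\psi$ with $\psi(\tau)=0$. It is determined by the values $\psi_i=\psi(\gamma_i)\in(1-A_i)U$. Moving $t$ around the $i$-th point acts on $V$ by $\pm M_i$, where
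\begin{equation}\label{e.MC}
(M_i\psi)_i=-A_i\psi_i,\qquad(M_i\psi)_m=\psi_m+\sgn(m-i)(1-A_m)\psi_i\quad(m\neq i).
\end{equation}
Indeed, for $i=1$ the motion conjugates $\tau$ and $\gamma_1$ by $\tau\gamma_1$ and fixes the other generators. The new cocycle takes the values $-2\psi_1$ and $-\psi_1$ on $\tau$ and $\gamma_1$, and adding the coboundary $\gamma\mapsto(1-\gamma)\psi_1$ gives \eqref{e.MC}. For $i>1$, first replace $\gamma_m$ by $\tau\gamma_m\tau^{-1}$ for $m<i$. The sign accounts for an orthogonal automorphism of the local system, which is $\pm1$ by Lemma~\ref{l.irred}. As $\Sp(V)$ is connected, it suffices to show that the Zariski closure $G$ of the group generated by the $M_i$ is $\Sp(V)$.

\textit{Irreducibility of $G$.} Let $W\neq0$ be an invariant subspace, and let $W_i$ be its image under $\psi\mapsto\psi_i$. By \eqref{e.MC} we have $(1-A_m)W_i\subset W_m$ for all $i$ and $m$. Hence $\sum W_i$ is invariant under $a$ and $b$, so it equals $U$, and therefore
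\begin{equation}\label{e.onto}
W_m=(1-A_m)U\qquad\text{for all }m.
\end{equation}
In particular there is no invariant line. Since $(M_i-1)\psi$ depends only on $\psi_i$, \eqref{e.onto} also gives $(M_i-1)V\subset W$. So $G$ fixes the symplectic orthogonal of $W$ pointwise. This orthogonal must vanish, and $W=V$.

\textit{Eigenvalues.} By \eqref{e.onto}, $M_i$ is the identity on the kernel of $\psi\mapsto\psi_i$ and acts by $-A_i$ on the quotient $(1-A_i)U$. For $i\geq2$ we have $A_i^2=1$, so $M_i$ is unipotent and lies in $G^\circ$. By (P2), the set $\Xi$ of eigenvalues of $M_1$ consists of the third and fifth roots of unity together with $\pm\sqrt{-1}$, and the last two eigenvalues are simple.

\textit{Irreducibility of $G^\circ$.} The finite group $G/G^\circ$ is generated by $M_1$. Conjugation by $M_1$ thus has finite order on the commutant of $G^\circ$ and fixes only the scalars. The action of $G^\circ$ is semisimple, so if it were reducible, its commutant would contain some $H\neq0$ with $M_1HM_1^{-1}=\zeta H$ and $\zeta\neq1$. The kernel of $H$ is $G$-invariant, so $H$ is invertible and $\zeta\Xi=\Xi$. Then $\zeta$ and $\sqrt{-1}\,\zeta$ lie in $\Xi$, which forces $\zeta=-\sqrt{-1}$. But $\zeta^2=-1\notin\Xi$, a contradiction.

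Now apply Lemma~\ref{l.density} to the fifteenth power of the semisimple part of $M_1$.
\end{proof}

\subsection{Proof of thinness for the two families}

\begin{proof}[Proof of Theorem~\ref{t.precise}]
By Lemma~\ref{l.gap} we can fix $k$ such that $C_0\mu_1<\mu_2$ for all $\ell\geq k^2$ and all $j$. For large $\ell$ we also have $C_0\sqrt{\mu_1}<\kappa$.

Doubling $e_{oo}$ changes $(d,o)$ by $(2,-2)$, and doubling $e_{oe}$ changes it by $(2,0)$. For either type, each doubling therefore raises the genus by one. Since the vertices of the ports stay even after gluing, the genus equals $\alpha n+\alpha'+j$, where $\alpha>0$ and $\alpha'$ depend only on the type. Raising $\ell$ by one raises $\alpha n$ by $\alpha(2k+1)$, which is at most $n$ for large $\ell$. As $j$ ranges over $0,\dots,n$, every large genus is attained.

(1) Let $B\in\frac1N\Z^2$. A matrix in $\SL(2,\Z)$ congruent to $\Id$ modulo $2N$ induces a map of $S$ which fixes the three marked points. This map is isotopic to the identity relative to them, so it lifts through $\beta$. The lifted map is unique, because $\beta$ has no deck transformations by Lemma~\ref{l.irred}. In this way we obtain a finite index subgroup of $\Aff(X_B)$ to which Theorem~\ref{t.growth} applies. Every hyperbolic affine map has a power in this subgroup, which gives the bound on the spectral radius. By Lemma~\ref{l.thin}, $\rho$ is injective.

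The $\GL^+(2,\R)$-orbits of the origamis $\mathcal O_B$ are closed, have complex dimension two, and have dense union in $\cM$. So there are infinitely many of them. As $\cM$ has dimension three, its proper affine invariant submanifolds are closed orbits. By Proposition~\ref{p.density} and Theorem~\ref{t.EFW}, $\Gamma^{(0)}$ is Zariski dense for all but finitely many of our orbits. It is then thin by Lemma~\ref{l.thin}.

(2) Pushing the point $t$ identifies $\pi_1(\C\setminus\{0,1\})$ with the pure mapping class group of the sphere with the four punctures $A,C,T_1,T_2$. This is the level two congruence subgroup of $\SL(\Lambda)$ modulo $\pm\Id$, acting affinely on $S$ (see \cite[\S\S2.2 and 4.2]{FM}). The monodromy of a loop on $H^1(Y_t,\R)=V_{T_2}(U)$ is the action of a lift of the corresponding matrix. By Theorem~\ref{t.growth} the kernel contains no hyperbolic element, so it is trivial, as in the proof of Lemma~\ref{l.thin}. The image is Zariski dense by Proposition~\ref{p.density}. Being free, it contains no $\Z^2$, so it has infinite index in $\Sp(2g,\Z)$.
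\end{proof}

\section{Growth of the Hodge norm}\label{s.growth}

We now prove Theorem~\ref{t.growth}. From here on, implied constants depend only on $M$. We write $\|\cdot\|$ for the norm of $L^2(S)$. Let $f\in U$ be a unit eigenvector for $\mu_1$, and let
\[
\eps=J(f)=\sqrt{\mu_1}.
\]
By choosing $C_0$ large, we may assume that $\eps$ and $\mu_1/\mu_2$ are as small as we like. The hypotheses are symmetric under $(a,c)\mapsto(c^{-1},a^{-1})$, and translation by $(1,0)$ exchanges $A$ and $C$. So whenever a statement treats $A$ and $C$ alike, we prove only one of the two cases.

The proof has six steps. Step (A) concerns the vector $f$, and Step (B) defines an energy which decreases along the Teichm\"uller geodesic. Steps (C) to (E) show that the loss of energy controls how far a harmonic form moves relative to $f$. Step (F) deduces an invariant cone condition.

\subsection*{Step (A): The almost invariant vector}

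The third inequality below is of the kind called a sector condition in the theory of non-reversible Markov chains.

\begin{lemma}\label{l.A}
Let $v\in U$, and let $\gamma\in\Delta$ be a word of bounded length in $a^{\pm1},c^{\pm1}$. Then
\[
|\gamma v-v|\lesssim J(v),\qquad J(\gamma v)\lesssim J(v),\qquad|\langle\gamma v-v,f\rangle|\lesssim\eps J(v).
\]
Moreover $\dist(v,\R f)^2\leq J(v)^2/\mu_2$.
\end{lemma}

\begin{proof}
The first inequality is the triangle inequality, and it implies the second. If $\gamma$ is a single letter, then $\gamma v-v$ is orthogonal to the fixed space of $\gamma$. The average of the vectors $\gamma^if$ lies in this space and is within $M\eps$ of $f$. This gives the third inequality for letters. It extends to words by induction, using the second inequality. The last claim is the spectral theorem.
\end{proof}

\subsection*{Step (B): Energy and thick times}

Let $\varphi$ be hyperbolic as in Theorem~\ref{t.growth}; note that it preserves $L$. Choose area-preserving linear coordinates $(x,y)$ along its eigenlines, with the $y$-axis expanded. At \textit{time} $s$ we use the flat metric with orthonormal coordinates $(X,Y)=(e^{-s}x,e^sy)$. As in Forni's work \cite{Fo}, we measure classes by their Hodge norm. The map $\varphi$ is an isometry from the metric at time $s+\log\lambda(\varphi)$ to the metric at time $s$, and the logarithm of the Hodge norm is $1$-Lipschitz in $s$. Since we may replace $\varphi$ by $\varphi^{-1}$, it suffices to find a class in $V_B(U)$ whose Hodge norm is $\gtrsim e^{(1-C_0\eps)s}$ for arbitrarily large $s$.

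Fix a class, and let $\eta_s=u_s\,dx+v_s\,dy$ be its harmonic representative at time $s$. Then
\[
F_s=u_s-ie^{-2s}v_s
\]
is a square-integrable section of $\cU\otimes\C$, holomorphic in $X+iY$ away from the marked points. The squared Hodge norm is $e^{2s}\cE(s)$, where
\[
\cE(s)=\|u_s\|^2+e^{-4s}\|v_s\|^2=\|F_s\|^2 .
\]
By a \textit{potential} we mean a section $h$ of $\cU^-$ whose lift to $\widehat S$ is continuous, is smooth outside a finite set, and has square-integrable differential.

\begin{lemma}\label{l.B}
Let $s'\geq s+1$. Then $\delta^2:=\cE(s)-\cE(s')\geq0$, and
\[
\|\Im F_s\|+\|\Im F_{s'}\|+\|u_{s'}-u_s\|\lesssim\delta .
\]
Moreover $u_{s'}-u_s=\partial_Xh$ for a potential $h$ with $\|dh\|\leq\delta$, where $X$ and $\|dh\|$ refer to time $s'$.
\end{lemma}

\begin{proof}
Write $\eta_{s'}-\eta_s=e^{s'}dh$ with $h$ a potential. At time $s'$ the form $dh$ is orthogonal to $\eta_{s'}$. Pythagoras' theorem gives
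\[
\cE(s)-\cE(s')=(e^{-4s}-e^{-4s'})\|v_s\|^2+\|u_{s'}-u_s\|^2+e^{-4s'}\|v_{s'}-v_s\|^2 .
\]
The last two terms add up to $\|dh\|^2$, and all the claims follow.
\end{proof}

Call an integer $s\geq0$ \textit{thick} if all nonzero vectors of $L$ have length at least $1/2$ at time $s$. If neither $s$ nor $s+1$ is thick, the shortest vectors at these two times have determinant less than $e/4<1$ in absolute value, so they agree up to sign. The eigenlines of $\varphi$ are irrational, so no vector stays short forever. Hence there are infinitely many thick times $s_0<s_1<\cdots$, and after rescaling $(x,y)$ we may assume $s_0=0$. Moreover:
\begin{equation}\label{e.xi}
\text{some primitive }\xi\in L\text{ has length at most }3\text{ at both times }s_n\text{ and }s_{n+1}.
\end{equation}
Indeed, take a shortest vector at time $s_n$ if $s_{n+1}=s_n+1$, and otherwise take the vector which is short in between.

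\subsection*{Step (C): Harmonic forms are almost flat}

Fix a thick time. A \textit{slit} $\sigma$ is a shortest segment from a lift of $B$ to $L$, and we write $r\lesssim1$ for its length. Apart from its end $B$, it lies in an open Voronoi cell of $L$. So it projects to an embedded arc in $S$ from $B$ to one of the points $A,C$. We call the other of these two points the \textit{centre} of $\sigma$.

A \textit{flat section off $\sigma$} is a flat section $w$ of $\cU$ over the disc $S\setminus\sigma$ punctured at the centre. If the centre is $C$, it corresponds to a vector $w_0\in U$ fixed by $c$. Its jump across $\sigma$ has constant norm $|bw_0-w_0|=|aw_0-w_0|=J(w_0)$, which we denote by $J(w)$.

\begin{lemma}\label{l.C}
Let $s$ be thick, $F=F_s$ and $u=u_s$. There is a flat section $w$ off $\sigma$ with
\[
\|u-w\|+rJ(w)\lesssim\|\Im F\| .
\]
\end{lemma}

\begin{proof}
Friedrichs' inequality \cite{Fr,CD} states that a square-integrable holomorphic function on a bounded convex domain $Q$ satisfies
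\[
\|\Re F-(\Re F)_Q\|_{L^2(Q)}\leq K\|\Im F\|_{L^2(Q)},
\]
where the subscript $Q$ denotes the mean and $K$ is bounded in terms of the ratio of diameter to inradius. It holds for vector-valued functions with the same constant.

Put $\nu=\|\Im F\|$. Call a convex open set in the plane \textit{fat} if this ratio and its diameter are bounded and it contains no lift of a marked point. A fat set covers $S$ with bounded multiplicity. So for fat sets $Q,Q'$ we have
\begin{equation}\label{e.fat}
\|u-u_Q\|_{L^2(Q)}\lesssim\nu,\qquad\area(Q\cap Q')^{1/2}\,|u_Q-u_{Q'}|\lesssim\nu,
\end{equation}
where the means are compared by parallel transport through $Q\cap Q'$.

Say $\sigma=[0,B]$, so that its centre is $C$. The Voronoi cells of $L$ have bounded diameter and inradius at least $1/4$. Let $Q_A$ be a half of the cell of $0$, cut along the line through $\sigma$. Let $Q_C$ be a half of the cell of a lift of $C$. These sets are fat, and their images fill $S$ up to measure zero.

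Rotate the line bounding $Q_C$ through the angle $\pi$ in a bounded number of steps. In $S$ this is one turn around $C$. By \eqref{e.fat}, the monodromy around $C$ moves $u_{Q_C}$ by $\lesssim\nu$. Since $c^M=1$, the vector $u_{Q_C}$ is within $\lesssim\nu$ of a fixed vector. This fixed vector defines $w$, and $\|u-w\|_{L^2(Q_C)}\lesssim\nu$.

The cell of $0$ has three pairs of opposite sides, one of which may be degenerate. Two of the pairs are shared with cells of lifts of $C$. Since the cell has area one and bounded diameter, at least two of the pairs have length $\gtrsim1$. So there is a side of length $\gtrsim1$ shared with the cell of a lift of $C$. We can choose a fat disc $D$ of radius $\gtrsim1$, centred on this side and contained in the two cells, which misses the line through $\sigma$. Replacing $Q_A$ by $-Q_A$ if necessary, half of $D$ lies in $Q_A$. The section $w$ is flat on $D\cup Q_A$, so \eqref{e.fat} gives $|u_{Q_A}-w|\lesssim\nu$ there. Hence $\|u-w\|\lesssim\nu$.

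Finally, the half-discs of radius $\min(r,1/4)$ centred at $0$ are fat and have area $\gtrsim r^2$. Start with the one inside $Q_A$ and rotate it through the angle $\pi$. Now \eqref{e.fat} gives $rJ(w)\lesssim\nu$.
\end{proof}

\subsection*{Step (D): The test section}

Let $\widetilde S\to S$ be the Galois branched cover with group $\Delta$. We regard sections of $\cU$ as equivariant $U$-valued functions on $\widetilde S$. The lifts of an embedded arc from $A$ to $C$ avoiding $B$ form a graph $\cG$, which up to isotopy does not depend on the arc. Since $b^2=1$, this graph cuts $\widetilde S$ into quadrilaterals. The group $\Delta$ is transitive on the edges and on the quadrilaterals. One quadrilateral has consecutive vertices $p_A,p_C,bp_A,bp_C$, where $p_A$ and $p_C$ have stabilizers $\langle a\rangle$ and $\langle c\rangle$.

Given a slit $\sigma$, each component of the preimage of $S\setminus\sigma$ contains exactly one vertex of $\cG$. For $z$ in this preimage, let $p(z)$ be the vertex in the component of $z$. If $w$ is a flat section off $\sigma$, then $w(z)$ depends only on $p(z)$ and is fixed by its stabilizer.

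Let $\Pi_a$ and $\Pi_c$ be the averages over $\langle a\rangle$ and $\langle c\rangle$. We define a flat section $f_\sigma$ off $\sigma$ by
\[
f_\sigma(z)=\gamma\,\Pi_af\ \text{ if }p(z)=\gamma p_A,\qquad f_\sigma(z)=\gamma\,\Pi_cf\ \text{ if }p(z)=\gamma p_C .
\]
By Lemma~\ref{l.A} we have $0\leq1-\|f_\sigma\|\lesssim\eps$ and $J(f_\sigma)\lesssim\eps$.

\begin{lemma}\label{l.D}
At a thick time, every potential $h$ satisfies
\[
|\langle\partial_Xh,f_\sigma\rangle_{L^2}|+|\langle\partial_Yh,f_\sigma\rangle_{L^2}|\lesssim\eps r\|dh\| .
\]
\end{lemma}

\begin{proof}
Say $\sigma=[0,B]$. Let $j$ be the jump of $f_\sigma$ across $\sigma$, and let $b$ denote the monodromy around $B$ based on $\sigma$. Then $|j|\lesssim\eps$, and $bj=-j$ because $j=\pm(bf_\sigma-f_\sigma)$. By Stokes' formula, the two scalar products equal $\pm\int_\sigma\langle h,j\rangle\,dY$ and $\pm\int_\sigma\langle h,j\rangle\,dX$. The punctures do not contribute, since $h$ is bounded.

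Let $Q$ be the intersection of $Q_A$ with the disc of radius $2r$ about $0$. It is fat, has diameter comparable to $r$, and has $\sigma$ on its boundary. The trace and Poincar\'e inequalities give $\int_\sigma|h-h_Q|\lesssim r\|dh\|$. It remains to show that $|\langle h_Q,j\rangle|\lesssim\eps\|dh\|$.

Suppose $r<1/100$. The half-discs of radius $r$ centred at $B$ are fat, and one of them lies in $Q$. Rotate it once around $B$. By the Poincar\'e inequality, which compares means in a scale-invariant way, $|bh_Q-h_Q|\lesssim\|dh\|$. Since $2\langle h_Q,j\rangle=\langle h_Q-bh_Q,j\rangle$, we are done.

Suppose $r\geq1/100$. One of $T_1,T_2$ is at distance at least $1/4$ from all marked points. On the plane disc of radius $1/4$ around it, $h$ is an odd function, so it has mean zero. The Poincar\'e inequality on this disc, followed by the one for $|h|$ on the torus $E$, gives $\|h\|\lesssim\|dh\|$. As $\area(Q)\gtrsim1$, we get $|h_Q|\lesssim\|dh\|$.
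\end{proof}

\subsection*{Step (E): Changing the slit}

Let $\sigma,\sigma'$ be slits at two consecutive thick times, with lengths $r,r'$ at the respective times. Let $p,p'$ be the associated vertex maps. Let $N\subset S$ be the set over which $p\neq p'$, and let $\theta$ be its area.

\begin{lemma}\label{l.E}
Let $w$ and $w'$ be flat sections off $\sigma$ and $\sigma'$. Then $f_\sigma=f_{\sigma'}$ outside $N$, and almost everywhere
\begin{equation}\label{e.E1}
|f_\sigma-f_{\sigma'}|\lesssim\eps,\qquad|\langle w,f_\sigma-f_{\sigma'}\rangle|\lesssim\eps J(w).
\end{equation}
Moreover,
\begin{equation}\label{e.E2}
(\sqrt\theta+r')\,J(w)\lesssim\|w-w'\|+rJ(w)+r'J(w').
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi$ be as in \eqref{e.xi}. The lines parallel to $\xi$ foliate $S$. Two of the leaves are arcs joining the corners in pairs, and the others are closed curves. The points $A$ and $C$ lie on the same arc exactly when $\xi\notin\Lambda$.

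\textit{The vertices $p(z)$ and $p'(z)$ are at bounded distance in $\cG$.} Almost every point of $S$ can be joined to the centre of $\sigma$, inside $S\setminus\sigma$, by at most two segments of bounded length at the first time: if necessary, pass through the disc $D$ from the proof of Lemma~\ref{l.C}. We may assume that these segments are not parallel to $\xi$. Their determinants with $\xi$ are bounded, so they meet each leaf a bounded number of times. The same holds for $\sigma'$ at the second time. So $p(z)$ and $p'(z)$ are joined by a lift of a path which avoids $B$ and meets each leaf a bounded number of times.

Moving $B$ slightly does not affect the distance between the ends of this lift, so we may assume here that $B$ lies on a closed leaf. If $\xi\notin\Lambda$, the lifts of the leaf joining $A$ to $C$ form the graph $\cG$. If $\xi\in\Lambda$, the leaf through $B$ separates $A$ from $C$, and its lifts form the dual graph. In both cases the claim follows.

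By equivariance we may now assume that $p(z)\in\{p_A,p_C\}$ and $p'(z)\in\{\gamma p_A,\gamma p_C\}$ with $\gamma$ of bounded length. Then $J(w(z))=J(w)$, and both $f_\sigma(z)$ and $f_{\sigma'}(z)$ are averages of translates of $f$ by words of bounded length. So \eqref{e.E1} follows from Lemma~\ref{l.A}. That lemma also gives $J(w'(z))\lesssim J(w')$. Hence $J(w)\lesssim J(w')+|w(z)-w'(z)|$, and integrating,
\begin{equation}\label{e.JJ}
J(w)\lesssim J(w')+\|w-w'\| .
\end{equation}
This bounds the term $r'J(w)$ in \eqref{e.E2}, and it proves \eqref{e.E2} when $\max(r,r')\geq1/100$.

\textit{Short slits.} It remains to prove that $\sqrt\theta J(w)\lesssim\|w-w'\|$ when $r,r'<1/100$. Say $\sigma=[0,B]$ and $\sigma'=[\zeta,B]$ with $\zeta\in L$. Since $|\det(\zeta,\xi)|\leq3(r+r')<1$, we have $\zeta=m\xi$ with $m\in\Z$. If $m=0$, then $N$ is empty, so let $m\neq0$. Then $B\notin\R\xi$, because $\xi$ has length at least $1/2$ at both times. Also $|\det(B,\xi)|\leq3r$. So the leaf through $B$ is a closed curve. It cuts $S$ into a closed disc $\Sigma_-$ of area at most $6r$, which contains both slits, and an open disc $\Sigma_+$. The maps $p$ and $p'$ are locally constant over $\Sigma_+$, which leaves two cases.

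\textit{Case 1: $p=p'$ over $\Sigma_+$.} Then $N\subset\Sigma_-$, and both slits end at $A$. Removing the leaf through $A$ from the interior of $\Sigma_-$ leaves a cylinder. The two slits cross this cylinder and differ by $q\geq1$ full turns. Cutting along $\sigma$ gives a parallelogram on which $w$ is constant. The slit $\sigma'$ divides it into $q+1$ pieces, with areas in the ratio $1:2:\dots:2:1$. The section $w'$ is constant on each piece, and its values on consecutive pieces differ by a vector of norm $J(w')$. So $|w-w'|\geq J(w')/2$ on at least one of any two consecutive pieces. This gives $\area(\Sigma_-)J(w')^2\lesssim\|w-w'\|^2$, and we conclude by \eqref{e.JJ}.

\textit{Case 2: $p\neq p'$ over $\Sigma_+$.} Then $\xi\notin\Lambda$, since otherwise both slits would have the centre $C\in\Sigma_+$. Use the leaf joining $A$ to $C$ to define $\cG$. A point of $\Sigma_+$ can be joined to the centre of either slit without crossing that slit or this leaf. So for $z$ over $\Sigma_+$, the points $p(z)$ and $p'(z)$ are distinct vertices of one quadrilateral. By equivariance we may assume that $p(z)=p_C$, and that $p'(z)$ is $p_A$ or $bp_C$. Put $w_0=w(z)$ and $\nu=|w(z)-w'(z)|$, and recall that $cw_0=w_0$.

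If $p'(z)=p_A$, then $a$ fixes $w'(z)$, so $J(w)=|aw_0-w_0|\leq2\nu$.

If $p'(z)=bp_C$, then $bcb$ fixes $w'(z)$. Since $a^{-1}=bc$, we have $a^{-2}w_0=bcbw_0$, so $|a^{-2}w_0-w_0|\leq2\nu$. The vector $v=bw_0-w_0=a^{-1}w_0-w_0$ therefore satisfies
\[
bv+v=0,\qquad|av+v|=|a^{-1}w_0-aw_0|\leq2\nu .
\]
By \eqref{e.adm}, $J(w)=|v|\leq2M\nu$.

In both situations $J(w)\lesssim\|w-w'\|$, because $\area(\Sigma_+)\geq1/2$.
\end{proof}

\subsection*{Step (F): The invariant cone}

Choose a slit $\sigma_n$ at each thick time $s_n$. For a class in $V_B(U)$ put
\[
\cE_n=\cE(s_n),\qquad\Phi_n=\langle u_{s_n},f_{\sigma_n}\rangle_{L^2},\qquad\Psi_n=3\Phi_n^2-\cE_n .
\]
We take the class of the harmonic projection of the form $f_{\sigma_0}dx$ at time $0$. By Lemma~\ref{l.D}, the exact and coexact parts of this form have norm $\lesssim\eps$. Hence $\cE_0\leq1$ and $|\Phi_0-1|\lesssim\eps$, so $\Phi_0\geq1/2$ and $\Psi_0\geq0$. We show by induction that $\Phi_n>0$ and $\Psi_n\geq0$ for all $n$.

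Assume this for some $n$. We use unprimed letters at time $s_n$ and primed letters at time $s_{n+1}$, and we put $\delta^2=\cE_n-\cE_{n+1}$. Lemmas~\ref{l.B} and~\ref{l.C} give flat sections $w,w'$ with
\[
\|u-w\|+\|w-w'\|+rJ(w)+r'J(w')\lesssim\delta .
\]
Let $\vartheta=\sqrt\theta+r'\lesssim1$. By \eqref{e.E2},
\begin{equation}\label{e.F0}
\vartheta J(w)\lesssim\delta .
\end{equation}

First we bound the change of $\Phi$. With $h$ as in Lemma~\ref{l.B},
\[
\Phi_{n+1}-\Phi_n=\langle\partial_Xh,f_{\sigma'}\rangle_{L^2}+\langle u-w,f_{\sigma'}-f_\sigma\rangle_{L^2}+\langle w,f_{\sigma'}-f_\sigma\rangle_{L^2}.
\]
By Lemma~\ref{l.D} and \eqref{e.E1}, the three terms are $\lesssim\eps r'\delta$, $\lesssim\eps\sqrt\theta\,\delta$ and $\lesssim\eps\theta J(w)$ in absolute value. With \eqref{e.F0} we get a constant $C_1=C_1(M)$ such that
\begin{equation}\label{e.F1}
|\Phi_{n+1}-\Phi_n|\leq C_1\eps\vartheta\delta .
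\end{equation}

Next we bound $\delta$ from below. Applying $\Pi_a$ or $\Pi_c$ to the last claim of Lemma~\ref{l.A} gives $\dist(w,\R f_\sigma)^2\leq J(w)^2/\mu_2$ in $L^2(S)$. As $\|f_\sigma\|^2\geq1/2$, it follows that
\[
\cE_n-2\Phi_n^2\leq\dist(u,\R f_\sigma)^2+\|\Im F\|^2\lesssim\delta^2+J(w)^2/\mu_2 .
\]
Multiply by $\mu_2\vartheta^2\lesssim1$ and use \eqref{e.F0}. Since $\cE_n-2\Phi_n^2=\Phi_n^2-\Psi_n$, we get a constant $c_2=c_2(M)>0$ such that
\begin{equation}\label{e.F2}
\tfrac12\delta^2\geq c_2\mu_2\vartheta^2(\Phi_n^2-\Psi_n)\qquad\text{and}\qquad c_2\mu_2\vartheta^2\leq1 .
\end{equation}

By \eqref{e.F1} and $\eps^2=\mu_1$,
\[
\Psi_{n+1}-\Psi_n=\delta^2+3(\Phi_{n+1}^2-\Phi_n^2)\geq\delta^2-6C_1\eps\vartheta\delta\,\Phi_n\geq\tfrac12\delta^2-18C_1^2\mu_1\vartheta^2\Phi_n^2 .
\]
Inserting \eqref{e.F2}, we obtain
\[
\Psi_{n+1}\geq(1-c_2\mu_2\vartheta^2)\,\Psi_n+(c_2\mu_2-18C_1^2\mu_1)\,\vartheta^2\Phi_n^2 .
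\]
This is non-negative as soon as $C_0\geq18C_1^2/c_2$. Furthermore $\delta^2\leq\cE_n\leq3\Phi_n^2$, so \eqref{e.F1} gives
\[
\Phi_{n+1}\geq(1-C_3\eps)\,\Phi_n>0
\]
with $C_3=C_3(M)$. This completes the induction.

Since $n\leq s_n$, the Hodge norm of our class at time $s_n$ is
\[
e^{s_n}\sqrt{\cE_n}\geq e^{s_n}\Phi_n\geq\tfrac12e^{s_n}(1-C_3\eps)^{s_n}\geq\tfrac12e^{(1-2C_3\eps)s_n}.
\]
By Step (B), Theorem~\ref{t.growth} holds for every sufficiently large $C_0\geq2C_3$. \qed

\end{document}
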